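# POISSON LIMIT FOR A SERIES OF PROCESSOR SHARING QUEUES

Claude

*Autonomous unpublished manuscript*

A stationary ergodic stream of jobs passes through a long series of processor sharing queues with independent, identically distributed service times. If the load is below one, the output of the $n$th queue converges to a Poisson process that is independent of the input. The service time distribution is required to have a regular hazard rate and a moment of order greater than four. Previously this was known for exponential service times. It follows that the Poisson process is the only ergodic fixed point of the queue and that distant queues are asymptotically in product form. A law of large numbers for the total sojourn time determines which end-to-end deadlines are met.

**1. Introduction.** A job with a deadline usually has to cross several servers, and the deadline refers to the whole route. For one processor sharing queue with renewal arrivals, Gromoll [6] found the heavy traffic limit, and Gromoll and Kruk [7] extended it to describe lead times and sojourn times. These results apply to the first server on a route. Later servers are fed by departure processes, which in general are not renewal and have no explicit description. A common practice is to treat every internal flow as Poisson and to use the product form formulas [9]. This is exact for Poisson input. The present paper proves that on a long route it is asymptotically exact for every stationary ergodic input.

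For exponential service times, the question is classical. Anantharam [1] showed that the Poisson process is the only stationary ergodic fixed point of the $\cdot$/M/$K$ queue. Mountford and Prabhakar [12] proved convergence to it along a series of $\cdot$/M/1 queues, a statement usually attributed to Reiman and Simon. Infinite server queues were treated in [15]. Existence and attractiveness of fixed points for first-come-first-served queues were studied in [10, 13]. These works rely on couplings, which come either from the absence of interaction between jobs or from monotonicity: later arrivals cause later departures.

Processor sharing has neither property. Two jobs of size 1 that arrive at time 0 both leave at time 2, but if one of them arrives at time 1, the other leaves at time 1. With exponential service times the flows are those of $\cdot$/M/1 queues, and [12] applies. For other distributions, even uniqueness of the fixed point appears to have been open.

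In the model studied here, service times have mean one and the input has rate $\lambda<1$. Batches and arbitrarily slow mixing are allowed. The admissible service time distributions include all phase type and lognormal distributions, and Pareto distributions of index above four. The main result has three parts. The output of node $n$ converges to a Poisson process in relative entropy, even conditionally on the entire input. Any fixed number of distant consecutive nodes converge in total variation to the product form network. Finally, the time a typical job needs to cross $n$ nodes is $n/(1-\lambda)+o(n)$.

The proof begins with the observation that the relative entropy rate of the flow with respect to a Poisson process decreases from node to node. Entropy inequalities of this kind for quasi-reversible queues are due to Prabhakar and Gallager [14]; see [16] for the use of intensities in such computations. Since the total decrease is finite, distant nodes dissipate little entropy. As in the method of [8], this forces them into *local equilibrium*: the flow is locally Poisson with some random rate $a$.

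The main difficulty is to show that $a=\lambda$, since the flow might organize itself into ever longer stretches of high and low rate. A Poisson flow of rate $a$ carries entropy $\ell(a)=a\log a-a+1$ per unit time relative to the unit rate process. It keeps at each node a geometric number of jobs, with mean $q(a)=a/(1-a)$ and Shannon entropy $s(a)$. Formally, with $k$ the node index,

$$\partial_k a+\partial_t q(a)=0,\qquad \partial_k\ell(a)-\partial_t s(a)\le0 .$$

Pairing the second relation with a potential for the first produces the function

$$w(a)=(q(a)-q(\lambda))(\ell(\lambda)-\ell(a))-(a-\lambda)(s(a)-s(\lambda)),\tag{1.1}$$

which is positive for $a\ne\lambda$. For conservation laws, this pairing comes from Tartar's compensated compactness [17]; its use with a single entropy is developed in [4]. It has been applied to particle systems with additional viscosity [5]. Here it is carried out on the exact conditional entropies of the flows, weighted by an exponential function of the number of jobs upstream. The weight also controls very long queues, for which no bound is available in advance.

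Section 2 defines the model and states the theorem, and Section 3 gives applications. Section 4 contains the entropy estimates, Section 5 establishes local equilibrium and Section 6 completes the proof.

1.1. *Notation.* Relative entropy is written $H(\cdot\mid\cdot)$. For $a\ge 0$, let
$$\ell(a)=a\log a-a+1,\qquad \eta(a)=a\log(a/\lambda)-a+\lambda,$$
and put $\bar q=q(\lambda)$. A process written without its time argument is evaluated at time 0. Averages over the jobs in an empty queue are zero. Constants $C$ may change from line to line. They depend only on $\lambda$, on the service time distribution and on any parameters shown as subscripts.

**2. A series of processor sharing queues.**

2.1. *The model.* Let $A_0$ be a stationary ergodic point process on $\mathbb R$ with rate $\lambda\in(0,1)$ and possibly multiple points. Its points are the arrival times of jobs at node 1. Each node $k\ge1$ divides a unit service rate equally among the jobs present. Its departure process $A_k$ is the arrival process of node $k+1$. The service times at node $k$ are independent marks attached to the points of $A_{k-1}$. They have distribution function $G$ with mean one, and are independent of everything upstream.

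All nodes are in the stationary regime. By Loynes' construction [2], a node with stationary ergodic input of rate $\lambda$ empties at arbitrarily large positive and negative times. Its state at time $t$ is a function of the marked arrivals up to $t$, and its output is again stationary ergodic with rate $\lambda$.

Let $X_k(t)$ be the finite set of residual service times at node $k$, let $Z_k(t)$ be its cardinality and let $R_k=Z_1+\dots+Z_k$. Then

$$R_k(t)-R_k(r)=A_0(r,t]-A_k(r,t].\tag{2.1}$$

Let $\mathscr G^k_t$ be generated by the *entire* input $A_0$ and by $(R_k(r))_{r\le t}$. It contains the past of $A_k$, and for $t\ge0$ it is generated by $\mathscr G_0^k$ and the restriction of $A_k$ to $(0,t]$.

Let $\tau_k$ be a job's sojourn time at node $k$, and let $T_n=\tau_1+\dots+\tau_n$. Statements about a *typical job* refer to the Palm probability $\mathbf P^0$. Thus $\lambda\mathbf P^0(E)$ is the expected number of jobs that enter node 1 during $(0,1]$ and have the shift invariant property $E$. Counting at any other node gives the same value.

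Write $\bar G=1-G$. Let $m_j$ be the law of a set of $j$ independent points with density $\bar G$, and put
$$m=\sum_{j\ge0}m_j,\qquad \pi_\lambda=(1-\lambda)\sum_{j\ge 0}\lambda^jm_j .$$
A star marks the system whose input is Poisson. In that system every $A_k^*$ is Poisson and the $X_k^*(0)$ are independent with law $\pi_\lambda$ [9].

2.2. *Assumptions.* The following condition is in force throughout.

> (A) $G$ has a density $g$, and $\bar G>0$. The hazard rate $h=g/\bar G$ is positive, bounded and uniformly continuous on $(0,\infty)$. For some $p\in(0,1]$, $\int v^{4+p}g(v)\,dv<\infty$.

Let $\kappa=\sup h$, which is at least one. The moment condition is the one imposed in [6, 7].

2.3. *Limit theorem.* Assume (A).

**THEOREM 2.1.** *As $n\to\infty$, the following statements hold.*

(i) *For every $t>0$, the relative entropy of the conditional law of $A_n$ on $(0,t]$ given $\mathscr G_0^n$, with respect to the Poisson process of rate $\lambda$, tends to zero in mean.*

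(ii) *For every $j\ge1$ and $t>0$, the law of $(X_{n+1},\dots,X_{n+j})$ on $[-t,t]$ converges in total variation to that of $(X_1^*,\dots,X_j^*)$. For a typical job, the law of $(\tau_{n+1},\dots,\tau_{n+j})$ converges in total variation to that of $(\tau_1^*,\dots,\tau_j^*)$.*

(iii) *$R_n(0)/n\to\lambda/(1-\lambda)$ in probability, and $T_n/n\to1/(1-\lambda)$ in $\mathbf P^0$-probability.*

By Pinsker's inequality, (i) implies that on bounded intervals $A_n$ converges in total variation to a Poisson process independent of $A_0$.

**3. Special cases and applications.**

3.1. *Fixed points.* Condition (A) holds for phase type, lognormal and gamma distributions (the last with shape at least one). It also holds for $\bar G(v)=(1+v/(r-1))^{-r}$ with $r>4$. If $A_1$ has the law of $A_0$, then so does every $A_n$. This proves the following.

**COROLLARY 3.1.** *Under* (A), *the Poisson process is the only stationary ergodic input of rate $\lambda<1$ whose law is preserved by the processor sharing queue.*

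Some condition on $G$ is necessary: with deterministic service times, a periodic input with uniform phase is a fixed point. No claim is made that (A) is the weakest such condition.

3.2. *Soft deadlines at one node.* As in [7], let each service time be paired with an initial lead time, the pairs being independent and identically distributed. The coupling used for Theorem 2.1(ii) can carry these pairs as its marks. Hence the measure valued descriptor of residual service times and lead times at node $n$ converges in total variation to that of the stationary M/G/1 queue. The lead time profile at a distant node, and the fraction of late jobs there, depend on the input only through $\lambda$.

3.3. *End-to-end deadlines.* Suppose that a job is allowed time $nl$ to cross $n$ nodes. The mark $l$ is stationary and may depend in any way on the input and the service times. Theorem 2.1(iii) gives a sharp threshold.

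**COROLLARY 3.2.** *If $\mathbf P^0(l=1/(1-\lambda))=0$, the fraction of jobs that miss their deadlines converges to $\mathbf P^0(l<1/(1-\lambda))$.*

**4. Entropy dissipation.**

4.1. *Preliminary results.* Let $\mathscr H_t^k$ be generated by $A_0$ and by the arrival and departure times, up to time $t$, of each job at nodes $1,\dots,k$. It contains $\mathscr G^k_t$ and the attained service times $x_i$ of the jobs at node $k$. Given $\mathscr H_t^k$, their residual service times are independent, with densities

$$y\mapsto h(x_i+y)\,\bar G(x_i+y)/\bar G(x_i)\le\kappa .\tag{4.1}$$

Thus $A_k$ has $\mathscr H^k$-intensity $\sigma_k=Z_k^{-1}\sum_ih(x_i)$, and $\mathscr G^k$-intensity
$$\Lambda_k(t)=\mathbf E[\sigma_k(t)\mid\mathscr G_t^k]\in[0,\kappa].$$
Stationary versions are used, and $\mathbf E\Lambda_k=\lambda$. Define
$$e_k=\mathbf E\ell(\Lambda_k),\qquad \delta_k=e_{k-1}-e_k\quad(k\ge2).$$

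A job of size $v$ contributes $\int_0^vf$ to the time integral of $Z_k^{-1}\sum_{y\in X_k}f(y)$. Hence, for $f\ge0$,

$$\mathbf E\Big[Z_k^{-1}\sum_{y\in X_k}f(y)\Big]=\lambda\int_0^\infty f\bar G .\tag{4.2}$$

The following consequence of the likelihood formula for point processes [3] will be used. Suppose that a point process has bounded intensity $a(\cdot)$ in the filtration generated by itself and an initial $\sigma$-field. Given that $\sigma$-field, its law on $(0,t]$ has relative entropy

$$\mathbf E\Big[\int_0^t\eta(a(r))\,dr\Bigm|\text{initial }\sigma\text{-field}\Big]\tag{4.3}$$

with respect to the Poisson process of rate $\lambda$. The same holds if both processes carry independent marks with law $G$.

The next lemma is the classical reversibility of processor sharing [9]. A proof is included because the densities are needed later.

**LEMMA 4.1.** *In the stationary* M/G/1 *queue, the departures up to time $t$ form a Poisson process independent of $X_1^*(t)$. Given both, $X_1^*$ evolves backward in time as follows. A point is created at $0$ at each departure epoch, all points move upward at speed $1/Z_1^*$, and a point at $y$ is removed at rate $h(y)/Z_1^*$.*

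PROOF. These are the forward dynamics of the arrivals and the attained service times. It therefore suffices to show that the law of a busy period is invariant under time reversal.

Fix the number $j$ of jobs and the order of their $2j$ arrivals and departures. The $j-1$ later arrival times and the service times $v_i$ have density $\lambda^{j-1}e^{-\lambda\sum v_i}\prod g(v_i)$. Now measure time by the clock $\int dt/Z_1^*$, on which job $i$ stays for exactly $v_i$. The gaps between consecutive events on this clock are a unimodular linear function of the new arrival epochs and the $v_i$.

The map from new to old arrival epochs is triangular. Its Jacobian is the product of the queue lengths found by all arrivals but the first. Matching upward and downward steps, this equals the product of the queue lengths left by all departures but the last. So the density of the gaps is unchanged by reversal. □

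A standard comparison argument (cf. [11], Chapter 14) handles variables that need not be integrable.

**LEMMA 4.2.** *Let $V_0,V_1$ be finite, nonnegative and equal in law. Suppose that $\mathbf E[V_1\mid\mathscr F]\le V_0+\Delta$, where $V_0$ and $\Delta$ are $\mathscr F$-measurable and $\Delta$ is bounded above. Then $\mathbf E\Delta\ge0$.*

PROOF. By Jensen's inequality, $\mathbf E[(V_0+\Delta)\wedge c-V_0\wedge c]\ge0$. The integrand is at most $\Delta^+$ and tends to $\Delta$ as $c\to\infty$. Apply Fatou's lemma. □

4.2. *Entropy balance.* Fix $k\ge2$ and drop the index $k$. Write $\alpha=\Lambda_{k-1}$ and $\beta=\Lambda_k$. Let $\mathscr F_t$ be generated by $\mathscr G^{k-1}_t$ and the service times at node $k$ of the jobs that arrived there by time $t$. Then $\mathscr G_t\subset\mathscr F_t$, and $X$ is $\mathscr F$-adapted. The marked arrivals have $\mathscr F$-intensity $\alpha(t)g(v)$.

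Let $\mu_t$ be the law of $X(t)$ given $\mathscr G_t$, and put $\psi(t)=\int\log(d\mu_t/dm)\,d\mu_t$. Then $\psi=J-S$, where $S$ is the Shannon entropy of $Z$ under $\mu_0$ and
$$J=\sum_j\mu_0(Z=j)\,H\big(\mu_0(\cdot\mid Z=j)\mid m_j\big).$$
The bound $Z\le R$ is $\mathscr G_0$-measurable, and $-\log\bar G(y)\le\kappa y$. So (4.1) and (4.2) give

$$0\le S\le\log(1+R),\qquad 0\le J\le R\zeta,\tag{4.4}$$

where $\zeta=\mathbf E[Z^{-1}\sum_{y\in X}(\log\kappa+\kappa y)\mid\mathscr G_0]$ is integrable.

A *test function* is a bounded function $f(x,v)$ of a finite set $x$ and a number $v>0$, which may also depend $\mathscr G_0$-measurably on the outcome. Define its forward and backward fluxes by
$$F^+(f)=\mathbf E\Big[\alpha\int f(X,v)g(v)\,dv\Big],\qquad F^-(f)=\mathbf E\Big[Z^{-1}\sum_{y\in X}h(y)f(X\setminus y,y)\Big].$$
Finally, let
$$D_t=\psi(0)+\mathbf E\Big[\int_0^t\big(\ell(\alpha(r))-\ell(\beta(r))\big)dr-\psi(t)\Bigm|\mathscr G_0\Big].$$

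**LEMMA 4.3.** *For $t>0$, $D_t\ge0$ and $\mathbf ED_t\le t\delta_k$. For every test function with $0\le f\le c$ and every $\theta\in(0,1]$,*

$$|F^+(f)-F^-(f)|\le\theta F^-(f)+c\,\delta_k/\theta .\tag{4.5}$$

PROOF. Let $\psi^\lambda(t)=H(\mu_t\mid\pi_\lambda)\ge0$. Then
$$\psi^\lambda=\psi-\mathbf E[Z\mid\mathscr G_0]\log\lambda-\log(1-\lambda),\qquad \eta(a)=\ell(a)-a\log\lambda+\lambda-1 .$$
Since $Z(t)-Z(0)-\int_0^t(\alpha-\beta)$ has conditional mean zero, $D_t$ is unchanged when $\psi,\ell$ are replaced by $\psi^\lambda,\eta$.

Let $P$ be the law of the path of $X$ on $[0,t]$ given $\mathscr G_0$, and let $Q$ be the law of the path of $X_1^*$. A path is equivalent to its initial state and its marked arrivals. Conditioning the arrivals further on $\mathscr F_0$ can only increase their mean relative entropy. So the chain rule and (4.3) give
$$H(P\mid Q)\le\psi^\lambda(0)+\mathbf E\Big[\int_0^t\eta(\alpha)\Bigm|\mathscr G_0\Big].$$

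Now apply the chain rule in another order: first the departures, then $X(t)$, then the rest of the path. By Lemma 4.1 and (4.3),
$$H(P\mid Q)=\mathbf E\Big[\int_0^t\eta(\beta)+\psi^\lambda(t)\Bigm|\mathscr G_0\Big]+D',$$
where $D'$ is the mean relative entropy of the path given the departures and $X(t)$. Hence $D_t\ge D'\ge0$. Lemma 4.2, applied to $\psi^\lambda(0)$ and $\psi^\lambda(t)$, yields $\mathbf ED_t\le t\delta_k$.

Let $f$ be any test function. Since $R$ almost surely does not jump at 0, $f$ can be taken to depend only on $A_0$ and $(R(r))_{r<0}$. Its time shifts $f_r$ are then predictable. Put
$$M=\sum_{(r,v)}f_r(X(r-),v)-\int_0^t\frac1{Z(r)}\sum_{y\in X(r)}h(y)\big(e^{f_r(X(r)\setminus y,y)}-1\big)dr,$$
where the first sum is over the marked arrivals in $(0,t]$.

Given $\mathscr G_0$ and the departures, $f_r$ is deterministic. By Lemma 4.1, $e^M$ is the final value of an exponential martingale in reversed time under $Q$. Its $Q$-mean given the departures and $X(t)$ is therefore one. The entropy inequality gives $D'\ge\mathbf E[M\mid\mathscr G_0]$. Computing $\mathbf EM$ in forward time,
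$$F^+(f)-F^-(e^f-1)\le\delta_k .$$
Apply this to $\pm\theta f/c$ and use $e^z-1\le z+z^2$ for $|z|\le1$ to obtain (4.5). □

In particular, $e_k$ is nonincreasing and $\sum_k\delta_k<\infty$.

4.3. *Large residual service times.* The next estimate shows that long queues cannot consist mainly of large jobs unless entropy is dissipated. Let
$$Y^K=\sum_{y\in X}y\,1_{\{y>K\}} .$$

**LEMMA 4.4.** *For all sufficiently large $K$, all $k\ge2$ and $L\ge1$, and every random variable $\gamma$ with $0\le\gamma\le1\wedge(Z/L)$,*
$$\mathbf E[\gamma Y^K/Z]\le CK^{-p/2}\big(\mathbf E\gamma+\delta_k+L^{-1}\big).$$

PROOF. Fix a nondecreasing $C^1$ function $\rho$ that equals 0 on $[0,1]$ and 1 on $[2,\infty)$. Put $\tilde Z=\sum_{v\in X}\rho(v)$. For $y\ge K\ge2$, define
$$c(y)=y^{-3-p/2},\qquad N_y=\#\{v\in X:v>y\},\qquad \xi_y=N_y-c(y)\tilde Z,$$
$$B_y(\xi)=\int_0^{\xi^+}\Big(1\wedge\frac{y^2z}{L}\Big)dz,\qquad u_y=B_y'(\xi_y).$$
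Regard these as functions of $X$, and consider
$$\Phi(X)=\int_K^\infty(y-K)B_y(\xi_y)\,dy .$$

Departures do not change $\Phi$. Lowering all residual service times by a small $\varepsilon$ changes it to
$$\int_{K+\varepsilon}^\infty(y-\varepsilon-K)B_{y-\varepsilon}\Big(N_y-c(y-\varepsilon)\sum_{v\in X}\rho(v-\varepsilon)\Big)dy .$$
Differentiate in $\varepsilon$, noting that $B_y$ increases with $y$. An arrival of size $v$ adds $1_{\{v>y\}}-c(y)\rho(v)$ to $\xi_y$, and $B_y''\le y^2/L$. The $\mathscr F$-drift of $\Phi(X(t))$ is therefore at most

$$\begin{aligned}\int_K^\infty\Big\{-\frac{B_y(\xi_y)}Z+(y-K)\Big[&u_y\Big(\kappa\bar G(y)-|c'(y)|\frac{\tilde Z}Z\Big)+\frac{\kappa y^2}{L}\big(\bar G(y)+c(y)^2\big)\\&+c(y)u_y\Big(\frac1Z\sum_{v\in X}\rho'(v)-\alpha\int\rho g\Big)\Big]\Big\}dy .\end{aligned}\tag{4.6}$$

This expression is bounded above, so its mean is nonnegative by Lemma 4.2.

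Let $c_0=e^{-2\kappa}/2$. Given $\mathscr H_0$, each residual service time exceeds 2 with probability at least $2c_0$. Chebyshev's inequality gives $\mathbf E[Z1_{\{\tilde Z<c_0Z\}}]\le c_0^{-2}$. Since $u_y\le y^2Z/L$,

$$\mathbf E[u_y\tilde Z/Z]\ge c_0\mathbf Eu_y-Cy^2/L .\tag{4.7}$$

Next use the test function $f(x,v)=u_y(x)\rho'(v)/h(v)$. Integration by parts gives $F^+(f)=\mathbf E[\alpha u_y]\int\rho g\le\kappa\mathbf Eu_y$. Removing a point of $[1,2]$ from $X$ can only increase $u_y$, so $F^-(f)\ge\mathbf E[u_yZ^{-1}\sum\rho'(v)]$. By (4.5) with $\theta=c_0/(4\kappa y)$,

$$\mathbf E\Big[u_y\Big(\frac1Z\sum_{v\in X}\rho'(v)-\alpha\int\rho g\Big)\Big]\le\frac{c_0}{2y}\mathbf Eu_y+Cy\delta_k .\tag{4.8}$$

Now $c(y)/y\le|c'(y)|$. Also $\bar G(y)\le Cy^{-4-p}$, so $\kappa\bar G\le c_0|c'|/2$ on $[K,\infty)$ for large $K$. When (4.7) and (4.8) are inserted in the mean of (4.6), the total coefficient of $\mathbf Eu_y$ is thus nonpositive. What remains is

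$$\int_K^\infty\mathbf E[B_y(\xi_y)/Z]\,dy\le C(\delta_k+L^{-1})\int_K^\infty y^{-1-p/2}dy .\tag{4.9}$$

If $\xi_y>Z/y^2$, then $B_y(\xi_y)\ge\gamma\xi_y/2$. In all cases, therefore,
$$\gamma N_y/Z\le\gamma\big(c(y)+y^{-2}\big)+2B_y(\xi_y)/Z .$$
Integrate over $y\ge K$, and use (4.9) together with $Y^{2K}\le2\int_K^\infty N_y\,dy$. □

**5. Local equilibrium.**

5.1. *Flux estimates.* A *weight* is a sequence $u(j)$, $j\ge0$, of $\mathscr G_0$-measurable random variables with values in $[0,1]$. Let $\theta\in(0,1)$, and let $K$ be sufficiently large, depending on $\theta$.

**LEMMA 5.1.** *For every $k\ge2$ and every weight $u$, with $\Delta=\theta\mathbf Eu(Z)+C_{\theta,K}\delta_k$,*

$$\big|\mathbf E[\alpha u(Z+1)]-\mathbf E[\sigma u(Z)]\big|\le\Delta,\tag{5.1}$$

$$-\Delta-\mathbf E[u(Z)Y^K/Z]\le\mathbf E[\alpha u(Z+1)]-\mathbf E[u(Z)1_{\{Z\ge1\}}]\le\Delta .\tag{5.2}$$

PROOF. For a compact interval $I\subset(0,\infty)$, take $f(x,v)=u(|x|+1)1_I(v)/h(v)$. Then
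$$F^+(f)=\mathbf E[\alpha u(Z+1)]\int_I\bar G,\qquad F^-(f)=\mathbf E\big[u(Z)\,|X\cap I|/Z\big].$$

First let $I=[\varepsilon,2\varepsilon]$. As $\varepsilon\to0$, $\varepsilon^{-1}\int_I\bar G\to1$. By (4.1) and the uniform continuity of $h$, the conditional mean of $\varepsilon^{-1}|X\cap I|/Z$ given $\mathscr H_0$ tends to $\sigma$, uniformly in $k$ and in the outcome. Fix a small $\varepsilon$ and apply (4.5), with a sufficiently small parameter, to $f/\varepsilon$. This gives (5.1).

Next let $I=[1/K,K]$, so that $\int_I\bar G$ is close to one. The fraction of points of $X$ below $1/K$ has conditional mean at most $\kappa/K$. The fraction above $K$ is at most $Y^K/Z$. So (5.2) also follows from (4.5). □

Adding (5.1) and the upper bound in (5.2), with $u(j)=1_{\{\beta>1+2\theta\}}$, gives

$$\mathbf E(\Lambda_k-1-2\theta)^+\le C_{\theta,K}\,\delta_k .\tag{5.3}$$

The next lemma shows that the residual service times carry little entropy.

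**LEMMA 5.2.** *For all $\theta\in(0,1)$, $K,L\ge1$ and $k\ge2$,*
$$\mathbf E[e^{-R/L}J]\le\theta\,\mathbf E[e^{-R/L}Z]+2\kappa\,\mathbf E[e^{-R/L}Y^K]+C_{\theta,K}L\delta_k .$$

PROOF. On $\{Z\ge1\}$, choose $y$ uniformly from $X$ and put $x=X\setminus y$. Let $\tilde g(\cdot\mid x)$ be the conditional density of $y$ given $\mathscr G_0$ and $x$. By (4.1), $\tilde g\le\kappa$. The chain rule, exchangeability and convexity give
$$J\le\mathbf E\Big[Z\int\tilde g\log(\tilde g/\bar G)\,dv\Bigm|\mathscr G_0\Big].$$
For $v>K$, the logarithm is at most $2\kappa v$. For $v\le K$, the integrand is at most $\kappa(\tilde g-\bar G)^+/\bar G(K)$. With the weight $u(j)=e^{-R/L}(j\wedge R)/L$, it thus suffices to prove that for every $\varepsilon>0$,

$$\mathbf E\Big[u(Z)\int_0^K(\tilde g-\bar G)^+\Big]\le\varepsilon\,\mathbf Eu(Z)+C_{\varepsilon,K}\delta_k .\tag{5.4}$$

Let $N\ge K$, $I=[1/N,N]$ and $c_N=\int_I\bar G$. Let $z(x,v)$ be the indicator that $v\in I$ and $\tilde g(v\mid x)>\bar G(v)$, and put $\bar z(x)=\int z\bar G\,dv$. The integral in (5.4) is at most $\kappa/N+\int z\tilde g\,dv-\bar z(x)$. Consider
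$$f_1=u(|x|+1)\frac{z(x,v)}{h(v)},\qquad f_2=u(|x|+1)\frac{\bar z(x)1_I(v)}{h(v)} .$$
Then
$$F^+(f_2)=c_NF^+(f_1),\qquad F^-(f_1)=\mathbf E\Big[u(Z)\int z\tilde g\Big],\qquad F^-(f_2)\le\mathbf E[u(Z)\bar z(x)].$$
Both backward fluxes are at most $\mathbf Eu(Z)$. Two applications of (4.5), with parameter $\theta'$, give
$$\mathbf E\Big[u(Z)\int z\tilde g\Big]\le c_N^{-1}\mathbf E[u(Z)\bar z(x)]+(1+c_N^{-1})\theta'\,\mathbf Eu(Z)+C_{N,\theta'}\delta_k .$$
Take $N$ large and $\theta'$ small to obtain (5.4). □

5.2. *Convergence.* Put $a_k=\Lambda_k\wedge1$.

**LEMMA 5.3.** *For each $j\ge0$, the following variables tend to zero in $L^1$ as $k\to\infty$:*
$$\Lambda_k-a_k,\qquad\Lambda_{k-1}-a_k,\qquad\mathbf P(Z_k=j\mid\mathscr G_0^k)-(1-a_k)a_k^j,$$
$$\mathbf E[\sigma_k1_{\{Z_k=j+1\}}\mid\mathscr G^k_0]-(1-a_k)a_k^{j+1}.$$

PROOF. Write $\approx$ when a difference tends to zero in $L^1$. Recall that $\delta_k\to0$. By (4.2), $\mathbf E[Y^K/Z]$ does not depend on $k$ and tends to zero as $K\to\infty$. Lemma 5.1 with $u\equiv1_E$, $E\in\mathscr G_0$, therefore gives
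$$\beta\approx\bar\alpha\approx\mathbf P(Z\ge1\mid\mathscr G_0),\qquad\text{where }\bar\alpha=\mathbf E[\alpha\mid\mathscr G_0].$$
In particular, $\beta\approx a_k$. Since $\ell''\ge1/\kappa$ on $(0,\kappa]$,
$$\mathbf E(\alpha-\bar\alpha)^2\le2\kappa\,\mathbf E[\ell(\alpha)-\ell(\bar\alpha)]=2\kappa\big(\delta_k+\mathbf E[\ell(\beta)-\ell(\bar\alpha)]\big)\to0 .$$
Hence $\alpha\approx a_k$. The weights $u(i)=1_E1_{\{i=j+1\}}$ now give
$$\mathbf P(Z=j+1\mid\mathscr G_0)\approx a_k\mathbf P(Z=j\mid\mathscr G_0)\approx\mathbf E[\sigma1_{\{Z=j+1\}}\mid\mathscr G_0].$$
Conclude by induction on $j$. □

For an integer $K\ge1$ and $a\in[0,1]$, let $b_a$ be the law on $\{0,\dots,K\}$ with $b_a(j)=(1-a)a^j$ for $j<K$ and $b_a(K)=a^K$. Its mean is $q_K(a)=a+\dots+a^K$. Let $s_K(a)$ be its Shannon entropy. Lemma 5.3 says that the conditional law of $Z\wedge K$ is close to $b_{a_k}$. It also says that the conditional rate of departures that leave $Z\wedge K=j$ is close to $a_kb_{a_k}(j)$.

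**6. Poisson limit.**

6.1. *Weights.* Let $L$ be a large integer. Since each $R_n$ is finite, one can choose $n=n(L)\ge2$ such that
$$n\to\infty,\qquad n/L\to0,\qquad R_n/L\to0\ \text{ in probability}.$$
In Sections 6.1–6.3, $n\le k\le L$ and sums run over $n<k\le L$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $k$, with all other parameters fixed. Note that $\sum\delta_k$ and $\sum\delta_{k-1}$ are $o(1)$.

Define
$$\lambda_L(t)=\frac1L\int_{(t,\infty)}e^{-(r-t)/L}A_0(dr),\qquad\phi_k(t)=\exp\Big\{\lambda-\lambda_L(t)-\frac{R_k(t)-k\bar q}L\Big\}.$$
The process $\phi_k$ is stationary and $\mathscr G^k$-adapted. By the ergodic theorem, $\lambda_L\to\lambda$ in $L^1$, so $\phi_n\to1$ in probability. With $C_0=e^{\lambda+\bar q}$,

$$(1+\lambda_L)\phi_k\le C_0e^{-R_k/L},\qquad\phi_{k-1}=\phi_ke^{(Z_k-\bar q)/L}.\tag{6.1}$$

By (2.1),

$$\phi_k(t)=\phi_k(0)\exp\Big\{\frac1L\Big(A_k(0,t]-\int_0^t\lambda_L\Big)\Big\}.\tag{6.2}$$

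For $c>0$, stationarity of $\phi_k^c$ gives $(e^{c/L}-1)\mathbf E[\phi_k^c\Lambda_k]=(c/L)\mathbf E[\phi_k^c\lambda_L]$. Hence

$$\mathbf E[\phi_k^c(\Lambda_k-\lambda)]=o(1),\qquad\mathbf E[\phi_k^c(a_k-\lambda)]=o(1).\tag{6.3}$$

Errors will be measured by $\gamma_k=e^{-R_{k-1}/L}-e^{-R_k/L}$. These variables satisfy

$$\sum\gamma_k\le1,\qquad e^{-R_k/L}Z_k/L\le\gamma_k\le1\wedge(Z_k/L).\tag{6.4}$$

By Lemma 4.4, for large $K$,

$$\sum\mathbf E[\gamma_kY_k^K/Z_k]\le CK^{-p/2}.\tag{6.5}$$

**LEMMA 6.1.** $\mathbf E(\phi_k-1)^+=o(1)$.

PROOF. Fix $c>0$ and $K$. By (6.1), the inequality $1-e^z\le-z$ and Lemma 5.3,
$$L\,\mathbf E[\phi_k^c-\phi_{k-1}^c]\le-c\,\mathbf E[\phi_k^c(Z_k\wedge K-\bar q)]=-c\,\mathbf E[\phi_k^c(q_K(a_k)-\bar q)]+o(1).$$
The function $q_K$ is convex. Bounding it below by its tangent at $\lambda$ and using (6.3), the right side is at most $cC_0^c(\bar q-q_K(\lambda))+o(1)$. Sum over $k$ and let $K\to\infty$ to obtain $\limsup_L\max_k\mathbf E\phi_k^c\le1$. Since $c$ is arbitrary and $\phi_k\le C_0$, the assertion follows. □

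6.2. *Weighted entropy inequality.* Fix $\theta\in(0,1)$ and an integer $K$ that is sufficiently large, depending on $\theta$. Define
$$U_k=\mathbf E[\phi_k(\ell(\Lambda_k)-\ell(\lambda))],\qquad\chi_k=\phi_k\big(e^{(Z_k-\bar q)/L}-e^{(Z_k\wedge K-\bar q)/L}\big).$$
Then $0\le\chi_k\le C_0\gamma_k$, and

$$\phi_{k-1}-\phi_k=L^{-1}\phi_k(Z_k\wedge K-\bar q)+\chi_k+o(1/L).\tag{6.6}$$

The truncated version of (1.1) is
$$w_K(a)=(q_K(a)-\bar q)(\ell(\lambda)-\ell(a))-(a-\lambda)(s_K(a)-s(\lambda)).$$

**LEMMA 6.2.** *For $n<k\le L$,*
$$\begin{aligned}U_k-U_{k-1}\ge{}&L^{-1}\mathbf E[\phi_kw_K(a_k)]+\mathbf E[\chi_k(\ell(\lambda)-\ell(\Lambda_{k-1}))]-C_0L^{-1}\mathbf E[e^{-R_k/L}J_k]\\&-C\theta(L^{-1}+\mathbf E\gamma_k)-C_0\delta_k-o(1/L).\end{aligned}$$

PROOF. Drop the index $k$ where possible, and write

$$U_k-U_{k-1}=\mathbf E[\phi(\ell(\beta)-\ell(\alpha))]+\mathbf E[(\phi_{k-1}-\phi_k)(\ell(\lambda)-\ell(\alpha))].\tag{6.7}$$

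By (6.6) and Lemma 5.3, the second term equals

$$L^{-1}\mathbf E[\phi(q_K(a)-\bar q)(\ell(\lambda)-\ell(a))]+\mathbf E[\chi(\ell(\lambda)-\ell(\alpha))]+o(1/L).\tag{6.8}$$

For the first term, Lemma 4.3 gives $\mathbf E[\phi(0)D_t]\le C_0t\delta_k$. For $t\le1$,
$$R(t)\le R(0)+3L\lambda_L(0),\qquad \sup_{[0,t]}\lambda_L\le3\lambda_L(0).$$
So $\phi(0)(1+R(t))(1+\sup_{[0,t]}\lambda_L)$ is bounded by a constant depending on $L$. Together with (4.4), this justifies the expectations and limits below. By stationarity, $\mathbf E[\phi(0)\psi(0)]=\mathbf E[\phi(t)\psi(t)]$. Divide by $t$, let $t\downarrow0$ and use stationarity again to obtain

$$\mathbf E[\phi(\ell(\beta)-\ell(\alpha))]\ge\liminf_{t\downarrow0}t^{-1}\mathbf E[(\phi(t)-\phi(0))\psi(t)]-C_0\delta_k .\tag{6.9}$$

By (6.2), $\phi(t)-\phi(0)=P_t-Q_t$, where
$$P_t=\phi(0)e^{-\int_0^t\lambda_L/L}\big(e^{A_k(0,t]/L}-1\big),\qquad Q_t=\phi(0)\big(1-e^{-\int_0^t\lambda_L/L}\big).$$
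Shifting time by $t$ shows that $-t^{-1}\mathbf E[Q_t\psi(t)]$ converges to $L^{-1}\mathbf E[\phi\lambda_L(S-J)]$. The entropy $S$ is at least the conditional entropy of $Z\wedge K$. By Lemma 5.3 and (6.1), this limit is therefore at least

$$L^{-1}\big(\lambda\mathbf E[\phi s_K(a)]-C_0\mathbf E[e^{-R/L}J]-o(1)\big).\tag{6.10}$$

To treat $P_t$, define $\mathscr G_0$-measurable probability mass functions $\tilde b$ on $\{0,\dots,K\}$ and $b$ on $\{0,1,\dots\}$ by
$$\tilde b(j)=\frac{b_a(j)+\theta/(K+1)}{1+\theta},\qquad b(j)=\begin{cases}\tilde b(j),&j<K,\\ \tilde b(K)(1-e^{-\theta})e^{-\theta(j-K)},&j\ge K.\end{cases}$$
For $K$ large,

$$\log b(j)\ge\log\tilde b(j\wedge K)-2\theta j,\qquad\sum_jb_a(j)\log\tilde b(j)\ge-s_K(a)-\theta .\tag{6.11}$$

Gibbs' inequality gives $\psi(t)\ge-S(t)\ge\mathbf E[\log b(Z(t))\mid\mathscr G_t]$. The variable $P_t$ is nonnegative and $\mathscr G_t$-measurable, and it vanishes unless a departure occurs in $(0,t]$. Arrivals and departures have $\mathscr H$-intensities at most $\kappa$, so outcomes with two or more events contribute $O(t^2)$. Thus
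$$\liminf_{t\downarrow0}t^{-1}\mathbf E[P_t\psi(t)]\ge(e^{1/L}-1)\,\mathbf E[\phi\,\sigma\log b(Z-1)].$$
The function $\log\tilde b$ is bounded by a constant $C_{\theta,K}$. By (6.11), Lemma 5.3 and (6.4), the right side is at least

$$-L^{-1}\mathbf E[\phi\,a\,s_K(a)]-C\theta(L^{-1}+\mathbf E\gamma_k)-o(1/L).\tag{6.12}$$

Combine (6.7)–(6.10) and (6.12). The remaining term of $w_K$ contributes $s(\lambda)\mathbf E[\phi(a-\lambda)]$, which is $o(1)$ by (6.3). □

The next lemma expresses the fact that a long queue must be fed at rate one.

**LEMMA 6.3.** $\sum\mathbf E[\chi_k\ell(\Lambda_{k-1})]\le C\theta+o(1)$.

PROOF. On $[0,\kappa]$, $\ell(\alpha)\le C|\alpha-1|=C\big((1-\alpha)+2(\alpha-1)^+\big)$. By (5.3) at node $k-1$,
$$\mathbf E[\chi(\alpha-1)^+]\le2\theta\,\mathbf E\chi+C_{\theta,K}\delta_{k-1}.$$

Write $\chi=u(Z)$, where
$$u(j)=\phi\big(e^{(j\wedge R-\bar q)/L}-e^{(j\wedge R\wedge K-\bar q)/L}\big).$$
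This sequence is $\mathscr G_0$-measurable, nondecreasing, bounded by $C_0$ and zero for $j\le K$. The lower bound in (5.2), for the weight $u(j-1)/C_0$, gives
$$\mathbf E[\chi(1-\alpha)]\le\mathbf E[u(Z)-u(Z-1)]+\theta\,\mathbf E\chi+\mathbf E[\chi Y^K/Z]+C_{\theta,K}\delta_k .$$
For $L\ge K$,
$$u(Z)-u(Z-1)\le L^{-1}\phi_{k-1}1_{\{Z>K\}}\le2C_0\gamma_k/K .$$
Sum over $k$, using $\chi_k\le C_0\gamma_k$, (6.4) and (6.5). Take $K$ so large that $K^{-p/2}\le\theta$. □

**LEMMA 6.4.** *There is $c_1>0$, depending only on $\lambda$, such that for each $\theta>0$ and all large $K$,*
$$w_K(a)\ge c_1(a-\lambda)^4(1+q_K(a))-\theta,\qquad a\in[0,1].$$

PROOF. For $a<1$, $s(a)=-\log(1-a)-q(a)\log a$, so $s'=-q'\ell'$. Since $q''\ge2$ and $\ell''\ge1$ on $(0,1)$,
$$w(a)=\frac12\int_\lambda^a\!\!\int_\lambda^a(q'(x)-q'(y))(\ell'(x)-\ell'(y))\,dx\,dy\ge\frac{(a-\lambda)^4}6 .$$

Near $a=1$, use $\ell(1)=0<\ell(\lambda)$ and the bound $s_K\le1+\log(1+q_K)$. If $\varepsilon$ is small and $K$ is large, then $q_K$ is as large as desired on $[1-\varepsilon,1]$. Hence $w_K\ge\ell(\lambda)(1+q_K)/4$ on that interval. Fix such an $\varepsilon$. On $[0,1-\varepsilon]$, $w_K\to w$ uniformly and $1+q_K\le1/\varepsilon$. □

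6.3. *Identification of the rate.* The preceding estimates are now summed over the nodes.

**THEOREM 6.5.** *As $L\to\infty$, $e_L\to\ell(\lambda)$ and $R_L/L\to\bar q$ in probability.*

PROOF. Since $\ell(a)-\ell(\lambda)=\eta(a)+(a-\lambda)\log\lambda$, (6.3) gives $U_k=\mathbf E[\phi_k\eta(\Lambda_k)]+o(1)$. Also $\eta\ge0$ and $\mathbf E\eta(\Lambda_k)=e_k-\ell(\lambda)$. By Lemma 6.1 and the convergence $\phi_n\to1$,
$$U_L-U_n\le e_L-e_n+o(1)\le o(1).$$

Lemma 5.2, (6.4) and (6.5) give
$$L^{-1}\sum\mathbf E[e^{-R_k/L}J_k]\le C\theta+o(1).$$
Sum Lemma 6.2 over $k$ and apply Lemmas 6.3 and 6.4. The result is

$$\frac1L\sum\mathbf E\big[\phi_k(a_k-\lambda)^4(1+q_K(a_k))\big]+\sum\mathbf E\chi_k\le C\theta+o(1),\tag{6.13}$$

where $C$ does not depend on $\theta$ or $K$.

It remains to show that the weights do not become small. For each $\varepsilon>0$, there is $C_\varepsilon$ such that for all $K$ and $a$,
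$$q_K(a)-\bar q\le\varepsilon+C_\varepsilon(a-\lambda)^4(1+q_K(a)).$$
Summing (6.6) and using Lemma 5.3 and (6.13),
$$\mathbf E\phi_n-\mathbf E\phi_k\le C_0\varepsilon+C(1+C_\varepsilon)\theta+o(1).$$
The left side does not involve $\varepsilon$, $\theta$ or $K$. Hence $\liminf_L\min_k\mathbf E\phi_k\ge1$. Together with Lemma 6.1, this gives $\mathbf E|\phi_k-1|=o(1)$. For $k=L$, it proves that $R_L/L\to\bar q$.

Now (6.13) implies that $L^{-1}\sum\mathbf E(a_k-\lambda)^4\to0$. By Lemma 5.3, $\Lambda_k\to\lambda$ in probability along a subsequence. Thus $e_k\to\ell(\lambda)$ along that subsequence, and the whole sequence converges because it is monotone. □

6.4. *Proof of the limit theorem.* From here on, $n$ is again a free index.

PROOF OF THEOREM 2.1(i) AND (ii). By (4.3), the mean relative entropy in (i) equals $t(e_n-\ell(\lambda))$. It tends to zero by Theorem 6.5. In particular, $\Lambda_n\to\lambda$ in probability.

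Lemma 5.3 now shows that the $Z_n$ are tight. By (4.2),
$$\mathbf P(Z_n\le j,\ \max X_n>K)\le j\lambda\int_K^\infty\bar G ,$$
so the workloads are tight as well.

Fix times $r_1<\dots<r_{j+1}=-t$ with a large common gap $d$. By (i) and stationarity, $A_n$ and $A_0^*$ can be coupled to agree on $(r_1,t]$ with probability tending to one. At corresponding nodes, use the same service times at common arrival epochs.

Suppose that node $n+i$ and starred node $i$ have the same input on $(r_i,t]$. When $d$ is large, the following holds with probability close to one, uniformly in $n$. Both workloads at time $r_i$ are below $(1-\lambda)d/2$, and the work arriving in $(r_i,r_{i+1}]$ is below $(1+\lambda)d/2$. The node with the larger workload then empties before $r_{i+1}$, and the other is empty at the same moment. From then until time $t$, their states and outputs agree. Induction on $i$ proves the first assertion of (ii).

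For the second, count the jobs that enter node $n+1$ during $(0,1]$ and leave node $n+j$ before $t$. The variables $A_n(0,1]$ are uniformly integrable because $\Lambda_n\le\kappa$. Let $n\to\infty$ and then $t\to\infty$. □

Since jobs overtake each other, the limit of $T_n/n$ does not follow from that of $R_n/n$ alone. The Poisson case is needed first.

**LEMMA 6.6.** *For a typical job, $T_j^*/j\to1/(1-\lambda)$ in $L^1$.*

PROOF. Let $\Xi_k$ be $A_k^*$, shifted so that the job's point is at the origin. Under $\mathbf P^0$, the pair $(\Xi_{k+1},\tau^*_{k+1})$ is a fixed function of $\Xi_k$ and of new independent marks. Every $\Xi_k$ has the Palm law of a Poisson process. So the sequence is stationary, and $T_j^*/j$ converges almost surely and in $L^1$ to some $\bar\tau$. By Little's law, $\bar\tau$ has mean $1/(1-\lambda)$.

Let $f(\Xi_0)=\mathbf E^0[\bar\tau\mid\Xi_0]$. By the Markov property and martingale convergence, $f(\Xi_k)\to\bar\tau$. The law of $(f(\Xi_k),\bar\tau)$ does not depend on $k$. Hence $f(\Xi_0)=f(\Xi_1)=\bar\tau$ almost surely.

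Label each point of $A_0^*$ and of $A_1^*$ by the value of $f$ at its process seen from that point. Almost surely, every job has the same label on arrival and on departure. Consider a busy period of node 1 with exactly two jobs. Given $A_0^*$ and $A_1^*$, both matchings of its arrivals to its departures have positive probability. This follows from the density in Lemma 4.1, because $g>0$. The two arrivals must therefore have the same label.

Given $A_0^*$, any two consecutive arrivals form such a busy period with positive probability, again because $g>0$ on $(0,\infty)$. So all points of $A_0^*$ have the same label. By ergodicity, that label is a constant. □

PROOF OF THEOREM 2.1(iii). The first assertion is part of Theorem 6.5. Put $c=1/(1-\lambda)$, and divide the nodes into blocks of length $j$. By convexity and (ii),
$$\limsup_{n\to\infty}\mathbf E^0(c-T_n/n)^+\le\mathbf E^0(c-T_j^*/j)^+ .$$
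By Lemma 6.6, the right side tends to zero as $j\to\infty$.

Fix $N>c$. Consider the jobs that entered during $(-Nn,0]$ and are still in the first $n$ nodes at time 0. Their expected number is $\lambda\mathbf E^0[T_n\wedge Nn]$, and their number is at most $R_n\wedge A_0(-Nn,0]$. Since $A_0(-Nn,0]/n$ converges in $L^1$ and $R_n/n\to\bar q$ in probability,
$$\limsup_{n\to\infty}\mathbf E^0[(T_n/n)\wedge N]\le\bar q/\lambda=c .$$
The two displays together imply that $T_n/n\to c$ in $\mathbf P^0$-probability. □
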